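\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\R P^1}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\liea}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
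\DeclareMathOperator{\supp}{supp}

\title[Higher-rank lattice actions with prescribed entropy]
{Finitely differentiable actions by higher-rank lattices with prescribed entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a higher-rank simple Lie group $G$ and let $r$ be finite. We construct $C^r$ actions of $\Gamma$ on a closed manifold in which the topological entropy of each element is prescribed by an arbitrary bounded upper semicontinuous function on the regular geodesics of $\Gamma\backslash G/K$. For instance, the elements of positive entropy can be exactly those which share a power, up to conjugacy in $\Gamma$, with one given regular element. We obtain actions which are topologically conjugate neither to $C^\infty$ actions nor to actions that extend to $G$ up to a compact error. We also show that the theorem of Brown and Lee which passes from the entropy of one element to the entropy of a Cartan-invariant measure fails in every finite regularity.

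The construction compactifies a cocycle over the geodesic flow, and couples it to a path of smoothly conjugate flows whose entropy disappears in the limit. The path is built from a factorization into shears, given in the appendix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected simple Lie group with finite center and real rank at least $2$, and let $\Gamma<G$ be a lattice. By Margulis' superrigidity theorem \cite{Mar}, linear representations of $\Gamma$ come from $G$, up to compact errors. The \emph{Zimmer program} asks what survives when linear groups are replaced by diffeomorphism groups of closed manifolds; see \cite{Fis}. Three parts of the subject are relevant here.
\begin{enumerate}
\item (\emph{Small dimensions.}) Actions in sufficiently small dimension are isometric \cite{BFH,LM}. For lattices in $\SL(n,\R)$, actions in dimension $n-1$ are classified in \cite{BRHW}. In dimension $n$, positive entropy forces the lattice to be commensurable with $\SL(n,\Z)$ \cite{BL}, and real-analytic actions are classified in \cite{RW1}.
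\item (\emph{Invariant volume.}) In any dimension, a real-analytic action preserving an ergodic volume is homogeneous on an open dense set \cite{RW2}.
\item (\emph{Non-homogeneous examples.}) These are obtained from homogeneous actions by surgery \cite{KL,BF,FM}, or by inducing an action of a parabolic subgroup to $G$ \cite{Stu}.
\end{enumerate}

In all differentiable examples known to us, the entropy of $\gamma\in\Gamma$ depends only on the conjugacy class of $\gamma$ in $G$. Many rigidity proofs rest on a related principle: the dynamics of a single element of $\Gamma$ can be detected by a measure invariant under a maximal split Cartan subgroup $A<G$. Brown and Lee proved this for entropy, with no restriction on the dimension. Suppose that $\Gamma$ is cocompact or that $G$ has rank at least $3$. If one element of a $C^\infty$ action has positive topological entropy, then the suspension carries an $A$-invariant probability measure with positive fiber entropy \cite[Thm.~2.1]{BL}. Their proof uses infinite smoothness through the theory of Yomdin \cite{Yom} and Newhouse \cite{New}.

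We show that in every finite regularity this principle is false, and that there is a large new family of actions. In these actions the entropy can be assigned separately to the individual closed geodesics of the locally symmetric space.

\subsection{Main results}
Let $K<G$ be a maximal compact subgroup. A unit tangent vector to $G/K$ is \emph{regular} if it is tangent to only one maximal flat, and is \emph{singular} otherwise. Write $\ell(\gamma)=\inf_x d(x,\gamma x)$. An \emph{axis} of $\gamma$ is a unit speed geodesic $c$ with $\gamma c(t)=c(t+t_0)$ for some $t_0\ne0$; in this case $|t_0|=\ell(\gamma)$.

Call $\psi\colon T^1(G/K)\to[0,\infty)$ a \emph{profile} if it is bounded, upper semicontinuous, invariant under $\Gamma$ and under the geodesic flow, and zero on singular vectors. Set
\[
\psi(\gamma)=\sup\{\psi(v): v\text{ is tangent to an axis of }\gamma\},
\]
with $\psi(\gamma)=0$ if $\gamma$ has no axis.

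\begin{theorem}\label{thm:main}
There is a closed connected manifold $M$, depending only on $G$, with the following property. For every lattice $\Gamma<G$, every profile $\psi$ and every integer $r\ge1$, there is an action $\alpha\colon\Gamma\to\Diff^r(M)$ such that
\begin{enumerate}
\item $\htop(\alpha(\gamma))=\ell(\gamma)\psi(\gamma)$ for every $\gamma\in\Gamma$;
\item every $A$-invariant probability measure on the suspension $M^\alpha$ has zero fiber entropy for every $a\in A$;
\item $\alpha$ is $C^\infty$ on an invariant open dense set.
\end{enumerate}
\end{theorem}

The suspension and fiber entropy are recalled in \S\ref{sec:susp}.

An element of $G$ is \emph{$\R$-regular} if its hyperbolic part is conjugate into an open Weyl chamber of $A$. Such an element preserves a unique maximal flat and has regular axes. Say that two elements of $\Gamma$ are \emph{related} if a nonzero power of one is conjugate in $\Gamma$ to a nonzero power of the other.

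\begin{corollary}\label{cor:list}
Let $\gamma_1,\gamma_2,\dots$ be a finite or infinite list of pairwise unrelated $\R$-regular elements of $\Gamma$. Let $h_i\ge0$, and assume $h_i/\ell(\gamma_i)\to0$ if the list is infinite. For every $r$ there is a $C^r$ action $\alpha$ on $M$ such that $\htop(\alpha(\gamma_i))=h_i$ for all $i$, and $\htop(\alpha(\gamma))=0$ whenever $\gamma$ is related to no $\gamma_i$.
\end{corollary}

Thus the elements of positive entropy can form any prescribed union of classes of related $\R$-regular elements.

\begin{proof}
Choose an axis $c_i$ of $\gamma_i$. The set $V_i=\Gamma\dot c_i(\R)$ is closed, since it is the preimage of a compact subset of $\Gamma\backslash T^1(G/K)$. The stabilizer of $c_i$ in $\Gamma$ is virtually cyclic. Hence an element with an axis tangent to $V_i$ is related to $\gamma_i$, and the $V_i$ are disjoint. Let $\psi=h_i/\ell(\gamma_i)$ on $V_i$, and let $\psi=0$ elsewhere. For $t>0$ the set $\{\psi\ge t\}$ is a finite union of the $V_i$, so $\psi$ is a profile. Apply Theorem~\ref{thm:main}.
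\end{proof}

\subsection{Consequences for classification}
Since entropy is a topological invariant, these examples can be separated from the usual models without any regularity assumption on the conjugacy.

\begin{corollary}\label{cor:exotic}
For every lattice $\Gamma<G$ and every $r$, there is a $C^r$ action $\alpha$ on $M$ whose restriction to any finite-index subgroup $\Gamma'$ is not topologically conjugate
\begin{enumerate}
\item to a $C^\infty$ action on a closed manifold, or
\item to an action $\gamma\mapsto\pi(\gamma)\kappa(\gamma)$, where $\pi$ is a continuous action of $G$ and $\kappa$ takes values in a compact group of homeomorphisms commuting with $\pi(G)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Thm.~2.8]{PR}, some maximal flat $\mathcal F_0$ has cocompact stabilizer in $\Gamma$. This stabilizer contains a free abelian group $Z$ acting on $\mathcal F_0$ as a lattice of translations. Choose an $\R$-regular $\gamma_0\in Z$ and apply Corollary~\ref{cor:list} to this one element, with entropy $1$.

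An element of $Z$ with positive entropy is related to $\gamma_0$, so its translation vector lies on one of finitely many lines. Since $\dim\mathcal F_0\ge2$, a positive power of $\gamma_0$ is a product of two elements of $Z\cap\Gamma'$ with zero entropy. Commuting $C^\infty$ diffeomorphisms of a closed manifold satisfy $\htop(fg)\le\htop(f)+\htop(g)$ \cite[Thm.~B]{Hu}. This proves (1).

For an action as in (2), the maps $\pi(\gamma)\kappa(\gamma)$ and $\pi(\gamma)$ have the same entropy, as one sees by using a metric invariant under the compact group. Elements of $\Gamma'$ which are conjugate in $G$ then have the same entropy. The commensurator of $\Gamma$ is dense in $G$, by arithmeticity \cite{Mar}. The set $\{g:g\mathcal F_0\in\Gamma\mathcal F_0\}$ is closed and proper. So some $g$ in the commensurator satisfies $g\mathcal F_0\notin\Gamma\mathcal F_0$. Choose $n>0$ with $\gamma_0^n$ and $g\gamma_0^ng^{-1}$ both in $\Gamma'$. The second element has invariant flat $g\mathcal F_0$, so it is not related to $\gamma_0$. The two entropies are $n$ and $0$, which proves (2).
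\end{proof}

\subsection{Scope and sources of the construction}
Our manifolds have large dimension, and the construction does not produce volume-preserving actions. We do not settle the classification of $C^\infty$ actions. What we show is that a $C^\infty$ classification in terms of the known models would have no counterpart in any class $C^r$. This contrasts with the low-dimensional theorems of \cite{BFH,BRHW,LM}, which hold in finite regularity.

\begin{question}
For a $C^\infty$ action of $\Gamma$ on a closed manifold, does $\htop(\alpha(\gamma))$ depend only on the conjugacy class of $\gamma$ in $G$?
\end{question}

Several ingredients have precedents. The loss of entropy at small scales in class $C^r$ goes back to Misiurewicz \cite{Mis}. Driving a flow by the Iwasawa cocycle is Stuck's construction \cite{Stu}. The change of smooth structure in \S\ref{sec:slow} is a version, with corners, of the flattening trick of Muller and Tsuboi; see \cite{Tsu,Par}. The appendix uses Whitehead's lemma, Bennett's method of computing and then erasing the input \cite{Ben}, and a commutator localization of the kind found in \cite{BIP}.

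\section{Suspension space, three constructions, and the main technical results}

\subsection{Standing conventions}
The center of $G$ acts trivially on $G/K$, and our actions factor through $\Ad(\Gamma)$. We therefore assume that $G=\mathbf G(\R)^\circ$ for a connected adjoint algebraic $\R$-group $\mathbf G$. Fix $\Gamma$, $\psi$ and $r$.

Derivatives on a closed manifold are measured in a fixed finite atlas. A \emph{divisor} is a finite family $\cD$ of closed smooth hypersurfaces which are locally distinct coordinate hyperplanes. Its \emph{complement} is the complement of their union. A diffeomorphism \emph{preserves $\cD$} if it preserves each member.

A smooth family of maps between compact manifolds, depending on a parameter $L\ge L_0$, has \emph{exponential bounds} if each derivative in $L$ and the other variables is $O(e^{CL})$. The constant $C$ may depend on the order of the derivative.

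\subsection{Suspension and fiber entropy}\label{sec:susp}
For an action $\alpha$ of $\Gamma$ on a compact space $M$, the \emph{suspension} is
\[
M^\alpha=(G\times M)/\Gamma,\qquad (g,x)\gamma=(g\gamma,\alpha(\gamma^{-1})x).
\]
The group $G$ acts on the left. The \emph{fiber entropy} of an $a$-invariant probability measure is its entropy relative to the factor $G/\Gamma$.

More generally, consider a skew product $(\omega,x)\mapsto(T\omega,\alpha(\gamma_\omega)x)$ over an invertible probability-preserving transformation $T$. We say that $\alpha$ has \emph{no fiber entropy} if every invariant probability measure of every such skew product has zero entropy relative to $T$. This covers single elements of $\Gamma$ as well as translations of $M^\alpha$. We use the same term for actions of $G$.

\subsection{A base action which selects geodesics}
The first construction encodes $\psi$ in the recurrence of an action with no entropy.

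\begin{theorem}\label{thm:base}
There is a closed connected manifold $B$ with a divisor $\cD$ and complement $E$, depending only on $G$, for which the following holds. There are a $C^{r+1}$ action of $\Gamma$ on $B$, preserving $\cD$ and smooth on $E$, and a cocycle $\tau\colon\Gamma\times B\to\R$, smooth on $B$, such that:
\begin{enumerate}
\item The action has no fiber entropy.
\item If $\gamma$ has infinite order, $b\in E$ is $\gamma$-recurrent and $\tau(\gamma,b)\ne0$, then $\gamma b=b$ and $|\tau(\gamma,b)|\le\ell(\gamma)\psi(\gamma)$.
\item If $v$ is tangent to an axis of $\gamma$ and $\psi(v)>0$, then $\gamma$ fixes a point $b\in E$ with $|\tau(\gamma,b)|=\ell(\gamma)\psi(v)$.
\item Every $A$-invariant probability measure on $(G\times B)/\Gamma$ gives zero mass to $(G\times E)/\Gamma$.
\end{enumerate}
\end{theorem}

\subsection{An almost invariant height}
We want to run a flow of positive entropy for time $\tau$ over $E$, and a flow of zero entropy over $B\smallsetminus E$. To join the two, we need a proper function on $E$ which is very nearly invariant.

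\begin{theorem}\label{thm:slow}
Let $B$ be a closed manifold with a nonempty divisor $\cD$ and complement $E$. There is a second smooth structure on $B$ which agrees with the first on $E$, and in which all formerly smooth functions remain smooth. There is also a smooth proper function $L\colon E\to[1,\infty)$ such that, in the second structure:
\begin{enumerate}
\item The function $1/L$ extends by zero to a smooth function on $B$, and every derivative of $L$ is $O(L^2)$.
\item Let $\gamma$ preserve $\cD$ and be a $C^{r+1}$ diffeomorphism for the first structure. Then $\gamma$ is $C^r$, and the derivatives of $L\circ\gamma-L$ of orders $0,\dots,r$ are $O(e^{-CL})$ for every $C>0$.
\end{enumerate}
The second structure and $L$ do not depend on $r$.
\end{theorem}

\subsection{Conjugate flows which lose their entropy}
Let $Y$ be the unit tangent bundle of a closed oriented hyperbolic surface, and let $X$ generate a horocycle flow on $Y$. Write $\T=(\RP)^d$, and let $x_1,\dots,x_d$ be the coordinates on $\R^d\subset\T$. The fields $\partial_i$ and $x_i\partial_i$ extend smoothly to $\T$.

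\begin{theorem}\label{thm:flow}
There are $d$ and a smooth vector field $V$ on $F=Y\times\T$, both independent of $r$, such that the time-$t$ map of $V$ has topological entropy $|t|$ and the following holds. There are $L_0$, functions $k_i\in C^\infty(Y)$, and diffeomorphisms $\Psi_L$ of $F$ for $L\ge L_0$, such that $\Psi_L^{\pm1}$ have exponential bounds and
\[
(\Psi_L)_*V=V_0+L^{-1}X+P_L,\qquad V_0=\sum_i k_i(y)\,x_i\partial_i .
\]
All derivatives of $P_L$ of orders $0,\dots,r$, including those in $L$, are $O(e^{-L})$.
\end{theorem}

These three theorems are proved in \S\S\ref{sec:base}--\ref{sec:flow}. They are combined in \S\ref{sec:main}.

\section{Preliminaries, definitions, and auxiliary results}

\subsection{Extension by zero}
\begin{lemma}\label{lem:ext}
Let $f$ be a $C^r$ function on an open subset $O$ of a manifold. If its derivatives of orders $0,\dots,r$ tend to zero at every point of $\partial O$, then its extension by zero is $C^r$.
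\end{lemma}

\begin{proof}
Work in a chart. Let $x\in\partial O$ and let $y\in O$ be close to $x$. Apply the mean value theorem to the segment from $y$ to the first point of $[y,x]$ outside $O$. This gives $f(y)=o(|y-x|)$, which proves the case $r=1$. The general case follows by induction.
\end{proof}

\subsection{Actions with no fiber entropy}
\begin{lemma}\label{lem:zero}
\leavevmode
\begin{enumerate}
\item An algebraic action of $G$ on the real points of a projective variety has no fiber entropy.
\item Having no fiber entropy passes to products with trivial actions, and to skew products whose fiber maps are circle homeomorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), take a finite partition into semialgebraic sets of small diameter. Its $G$-translates are defined by boundedly many polynomials of bounded degree. By the bound on the number of sign patterns \cite{War}, the join of any $n$ translates has at most $Cn^C$ atoms. Hence the partition has zero relative entropy in every skew product, and (1) follows.

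Similarly, the join of $n$ homeomorphic images of a partition of the circle into arcs has at most $Cn$ atoms. So each extension in (2) has zero relative entropy. The Abramov--Rokhlin formula now gives (2).
\end{proof}

\subsection{Flats and the Iwasawa cocycle}\label{sec:flats}
Write $G=KAN$ and $\liea=\mathrm{Lie}(A)$, with the norm given by the metric of $G/K$. Let $k=\dim\liea$, $M_0=Z_K(A)$ and $P=M_0AN$. Define $I(g)\in\liea$ by $g\in K\exp(I(g))N$. Then $I(gma)=I(g)+\log a$ for $m\in M_0$ and $a\in A$. The formula
\[
\beta(g',gP)=I(g'g)-I(g)
\]
defines a smooth cocycle $G\times G/P\to\liea$.

Put $E_0=G/M_0A$. The map $gM_0\mapsto(gM_0A,I(g))$ identifies $G/M_0$ with $E_0\times\liea$. In these coordinates $G$ acts on the second factor by adding $\beta$, and the right action of $A$ is by translation.

Let $\mathbf P$ and $\mathbf P^-$ be the opposite minimal parabolic $\R$-subgroups determined by $A$ and $N$. Then $E_0$ is the set of real points of the open $\mathbf G$-orbit in $\mathbf G/\mathbf P\times\mathbf G/\mathbf P^-$. Apply functorial principalization \cite[Ch.~3]{Kol} to the complement of this orbit. The result is a smooth projective $\mathbf G$-variety over $\R$ which maps to $\mathbf G/\mathbf P$, and in which the complement of the orbit is a simple normal crossings divisor. Its components are invariant because $\mathbf G$ is connected.

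Let $B_0$ be the component of the real points that contains $E_0$. Thus $G$ acts smoothly on the closed manifold $B_0$, preserving a divisor with complement $E_0$. We regard $\beta$ as a smooth cocycle over $B_0$.

\section{Proof of Theorem \ref{thm:base}: selecting geodesics}\label{sec:base}

\subsection{A compactified space of geodesics}
Let $\Sigma$ be the product of the unit sphere of $\liea$ with a circle. For $\sigma\in\Sigma$, write $H=H(\sigma)$ for the first coordinate. Let $\lambda=\lambda(\sigma)$ be a smooth function of the second coordinate with range $[0,\sup\psi]$. Identify $\liea$ with $\R^k$ isometrically, and let $\pi_H$ be the orthogonal projection onto $H^\perp$.

Let $G$ act on $B_1=B_0\times\Sigma\times(\RP)^k$ by
\[
g(\xi,\sigma,z)=(g\xi,\sigma,z'),\qquad z_j'=z_j\exp\bigl((\pi_H\beta(g,\xi))_j\bigr).
\]
The divisor of $B_0$ and the hypersurfaces $z_j=0$ and $z_j=\infty$ form an invariant divisor. Let $E_1$ be its complement. The function
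\[
\theta(g,(\xi,\sigma,z))=\langle H,\beta(g,\xi)\rangle
\]
is a smooth cocycle over $B_1$.

For $e=(\xi,\sigma,z)\in E_1$, put $\nu=\pi_H(\log|z_1|,\dots,\log|z_k|)$. Let $\omega(e,t)\in G/M_0$ be the point with coordinates $(\xi,\nu+tH)$. Then
\begin{equation}\label{eq:omega}
g\,\omega(e,t)=\omega(ge,t+\theta(g,e)).
\end{equation}
The curve $c_e(t)=\omega(e,t)K$ is a unit speed geodesic. Up to a shift of time, every geodesic arises in this way, with any prescribed value of $\lambda$.

\begin{lemma}\label{lem:rec}
Suppose $e=(gM_0A,\sigma,z)\in E_1$ is recurrent under $\gamma\in G$. Then $\gamma$ has trivial unipotent part, and its hyperbolic part is $g\exp(t_0H)g^{-1}$ for some $t_0\in\R$. Moreover $\theta(\gamma^n,e)=nt_0+O(1)$.
\end{lemma}

\begin{proof}
Write the Jordan decomposition as $\gamma=\gamma_{\mathrm e}\gamma_{\mathrm h}\gamma_{\mathrm u}$. The space $E_0$ is the adjoint orbit of a regular vector of $\liea$. A recurrent vector of a linear map is fixed by the hyperbolic and unipotent parts of that map. So $\gamma_{\mathrm h}$ and $\gamma_{\mathrm u}$ lie in $gM_0Ag^{-1}$. Hence $\gamma_{\mathrm u}=1$ and $\gamma_{\mathrm h}=g\exp(H')g^{-1}$ with $H'\in\liea$.

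The powers of $\gamma_{\mathrm e}$ are bounded, so $\beta(\gamma^n,gP)=nH'+O(1)$. Recurrence of $z$ now gives $\pi_HH'=0$, that is, $H'=t_0H$.
\end{proof}

\subsection{A cocycle over the geodesic flow}
Write $g\cdot H$ for the initial velocity of $g\exp(tH)K$. By upper semicontinuity,
\[
\{(g,\sigma):\lambda(\sigma)\le\psi(g\cdot H(\sigma))\}
\]
is a closed subset of $\Gamma\backslash G\times\Sigma$. It is right $M_0$-invariant. Choose a smooth right $M_0$-invariant function $\varphi\ge0$ with exactly this zero set, such that every iterated derivative along left-invariant vector fields and along $\Sigma$ is bounded. To find one, sum countably many compactly supported bumps with rapidly decreasing coefficients, and average over $M_0$.

For $\gamma\in\Gamma$ and $e\in E_1$ define
\begin{equation}\label{eq:s}
s(\gamma,e)=\int_{-\theta(\gamma,e)}^0\varphi(\omega(e,t),\sigma)\,dt .
\end{equation}
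By \eqref{eq:omega} and the $\Gamma$-invariance of $\varphi$, this is a cocycle of $\Gamma$. It is the only ingredient of the construction which is not defined for all of $G$.

Let $\rho\ge0$ be a smooth function on $B_1$ which is locally the product of the squares of defining functions of the divisor, times a positive smooth function. Then $\rho\circ\gamma/\rho$ extends to a positive smooth function on $B_1$.

\begin{lemma}\label{lem:tempered}
For each $j$ there is $C_j$, independent of $\gamma$, such that the derivatives of $s(\gamma,\cdot)$ of order $j$ are $O_\gamma(\rho^{-C_j})$.
\end{lemma}

\begin{proof}
The statement is local on $B_1$. Near a point of $B_0$, use a smooth semialgebraic local section of $K\to G/P$ to write each $\xi\in E_0$ as $g_0(\xi)M_0A$ with $g_0(\xi)\in KN$. The map $g_0$ is smooth and semialgebraic. In semialgebraic coordinates, all derivatives of the matrix entries of $g_0^{\pm1}$ are continuous semialgebraic functions on $E_0$. By the {\L}ojasiewicz inequality \cite[\S2.6]{BCR}, each is locally bounded by a power of $\rho^{-1}$.

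The point $\omega(e,t)$ is represented by $g(e,t)=g_0(\xi)\exp(\nu+tH)$. The entries of $\exp(\pm\nu)$ are linear combinations of products of powers of the $|z_j|$, with exponents smooth in $\sigma$. So, for $t$ in a bounded interval, every derivative of $g^{-1}dg$ is bounded by a constant times a power of $\rho^{-1}$. The power does not depend on the interval.

Each derivative of $\varphi(g(e,t),\sigma)$ is a polynomial in these quantities. Its coefficients are left-invariant derivatives and $\Sigma$-derivatives of $\varphi$, which are bounded. Since $\theta(\gamma,\cdot)$ is smooth on $B_1$, the lemma follows.
\end{proof}

\subsection{The action on $B$}
By Lemmas \ref{lem:ext} and \ref{lem:tempered}, there is an integer $n_0$ such that $\rho^{n_0}s(\gamma,\cdot)$ extends by zero to a $C^{r+1}$ function on $B_1$ for every $\gamma$. On $B=B_1\times\RP$ set
\[
\gamma(e,w)=\Bigl(\gamma e,\ \Bigl(\frac{\rho(\gamma e)}{\rho(e)}\Bigr)^{n_0}\bigl(w+\rho(e)^{n_0}s(\gamma,e)\bigr)\Bigr),
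\qquad \tau(\gamma,(e,w))=\lambda(\sigma)\,\theta(\gamma,e).
\]
Affine maps of $\R$ extend to $\RP$, smoothly in their coefficients. So these maps are $C^{r+1}$.

Let $\cD$ consist of the divisor of $B_1$ and the hypersurface $w=\infty$. Then $E=E_1\times\R$. In the coordinate $\hat w=w/\rho^{n_0}$ on $E$,
\begin{equation}\label{eq:skew}
\gamma(e,\hat w)=(\gamma e,\hat w+s(\gamma,e)).
\end{equation}
Since $E$ is dense, we have an action on $B$. Clearly $\tau$ is a cocycle. We now check the four conclusions.

Conclusion (1) follows from Lemma~\ref{lem:zero}, starting from $B_0$ and adding one factor at a time.

For (2), let $b=(e,\hat w)$. Since $\tau(\gamma,b)\neq0$, we have $\lambda>0$. Apply Lemma~\ref{lem:rec}. Elliptic elements of $\Gamma$ have finite order, so $t_0\ne0$. By \eqref{eq:skew}, $s(\gamma^n,e)\to0$ along a sequence $n\to\infty$. In \eqref{eq:s} the integrand is nonnegative, and the intervals of integration exhaust a half-line. Hence $\varphi(\omega(e,0),\sigma)=0$, that is,
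\[
\psi(\dot c_e(0))\ge\lambda>0 .
\]
In particular $H$ is regular. As $\gamma$ commutes with its hyperbolic part, it follows that $\gamma\in g\exp(t_0H)M_0g^{-1}$. So $\gamma e=e$, $\theta(\gamma,e)=t_0$, and $c_e$ is an axis of $\gamma$. By flow invariance of $\psi$ we have $s(\gamma,e)=0$. Therefore $\gamma b=b$ and $|\tau(\gamma,b)|=\lambda\ell(\gamma)\le\ell(\gamma)\psi(\gamma)$.

For (3), write $v=g\cdot H$. This vector is regular, so its stabilizer is $gM_0g^{-1}$. Hence $\gamma\in g\exp(t_0H)M_0g^{-1}$ with $|t_0|=\ell(\gamma)$. Choose $e$ over $gM_0A$, with this $H$, such that $c_e$ is the given axis up to a shift and $\lambda=\psi(v)$. Then $\gamma e=e$, $\theta(\gamma,e)=t_0$ and $s(\gamma,e)=0$. Take $b=(e,0)$.

For (4), note that $[g,(e,w)]\mapsto ge$ is a $G$-equivariant map from $(G\times B)/\Gamma$ to $B_1$. If (4) failed, some point of $E_1$ would be recurrent under both $\exp H_1$ and $\exp H_2$, where $H_1,H_2\in\liea$ are linearly independent. By Lemma~\ref{lem:rec}, both vectors would lie on one line $\R\,\Ad(g)H$. This is impossible. \qed

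\section{Proof of Theorem \ref{thm:slow}: changing the smooth structure}\label{sec:slow}

\subsection{The new structure}
Write $e_3=\exp\circ\exp\circ\exp$ and $\ell_3=e_3^{-1}$. Choose a smooth odd homeomorphism $\Phi$ of $\R$ with $\Phi'>0$ away from $0$, such that $\Phi(y)=\exp(-e_3(1/y))$ for small $y>0$.

Let $J>0$ and $y'=\Phi^{-1}(J\Phi(y))$. For small $y>0$, put $h=1/y$ and $D=e_3(h)$. Then
\begin{equation}\label{eq:delta}
\frac1{y'}-\frac1y=-\int_0^{\log J}\ell_3'(D-t)\,dt .
\end{equation}
For $j\ge1$ we have $\ell_3^{(j)}(D)=O(D^{-j})$ and $e_3^{(j)}(h)=O(D(\log D)^{2j})$. So the right side of \eqref{eq:delta} and each of its derivatives in $(y,J)$ are $O(e_3(h)^{-1/2})$, locally uniformly in $J$. In particular $y'$ is a smooth function of $(y,J)$, including at $y=0$. By oddness the same is true for $J<0$.

Write the members of $\cD$ as the transverse zero sets of sections $x_1,\dots,x_p$ of Euclidean line bundles $\mathcal L_1,\dots,\mathcal L_p$. Being odd, $\Phi$ acts on each $\mathcal L_i$. Set
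\[
B'=\Bigl\{(b,y)\in\bigoplus_i\mathcal L_i:\ x_i(b)=\Phi(y_i)\text{ for all }i\Bigr\}.
\]
The equations with $y_i\ne0$ can be solved for $y_i$. The remaining ones have independent differentials because $\cD$ is a divisor. So $B'$ is a closed smooth manifold. The projection $B'\to B$ is a smooth homeomorphism, and it is a diffeomorphism over $E$. This is the second structure.

Let $\gamma$ be as in the theorem. In local orthonormal trivializations $x_i\circ\gamma=J_ix_i$, where $J_i$ is $C^r$ and nowhere zero. On $B'$, the map $\gamma$ is given by
\[
b\mapsto\gamma b,\qquad y_i\mapsto\Phi^{-1}(J_i(b)\Phi(y_i)).
\]
Hence it is $C^r$.

On $E$ put $h_i=1/|y_i|$ and $\delta_i=h_i\circ\gamma-h_i$. Each $h_i$ is bounded below, and its derivatives grow polynomially in $h_i$. By \eqref{eq:delta},
\begin{equation}\label{eq:deltai}
\text{the derivatives of $\delta_i$ of orders $0,\dots,r$ are }O\bigl(e_3(h_i)^{-1/2}\bigr).
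\end{equation}

\subsection{The height}
Let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. On $(0,\infty)^p$ define
\[
\mathfrak m(t_1,\dots,t_p)=\sum_i t_i\prod_j\vartheta(t_i/t_j).
\]
This function is homogeneous of degree one and lies between $\max t_i$ and $p\max t_i$. Near any point, it is independent of those variables which are smaller than $\frac12\max t_i$. It follows that its derivatives of positive order are bounded wherever $\max t_i$ is bounded below.

Set $h=\mathfrak m(h_1,\dots,h_p)$ and $L=e^h$. Then $L$ is proper on $E$, and every derivative of $h$ grows polynomially in $h$. With Lemma~\ref{lem:ext}, this gives (1).

For (2), write
\[
h\circ\gamma-h=\sum_i\delta_i\int_0^1\partial_i\mathfrak m(h_1+t\delta_1,\dots,h_p+t\delta_p)\,dt .
\]
The $\delta_i$ are bounded. So, near a point where $h$ is large, only indices with $h_i\ge h/(3p)$ contribute. By \eqref{eq:deltai}, the derivatives of $L\circ\gamma-L=L(e^{h\circ\gamma-h}-1)$ of orders $0,\dots,r$ are
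\[
O\bigl(L^2\,e_3(h/(3p))^{-1/2}\bigr).
\]
This is $O(\exp(-Ce^h))$ for every $C$. \qed

\section{Proof of Theorem \ref{thm:flow}: a path of conjugate flows}\label{sec:flow}

\subsection{Shears}
A \emph{shear field} on $\T$ is a field $g\,\partial_i$, where $g\in C^\infty(\T)$ does not depend on $x_i$. Contracting the $i$th coordinate by a factor multiplies this field by the same factor. So a shear becomes small after a suitable contraction, however complicated $g$ may be. The next proposition replaces a long piece of a flow by a fixed number of shears. It is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:shear}
There are integers $d$ and $p$, indices $i(1),\dots,i(p)$, and a compactly supported smooth flow $\Theta^t$ on $\R^d\subset\T$ with $\htop(\Theta^t)=|t|$, for which the following holds.

Given $r$ and $a_0$, there is $L_0$ and there are shear fields $Z_j=g_j\partial_{i(j)}$ and diffeomorphisms $\cE$ of $\T$. They depend smoothly on $L\ge L_0$, $|a|\le a_0$ and $\mu,\mu'\in[0,1]$, have exponential bounds, and satisfy:
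\begin{enumerate}
\item If $\mu=\mu'=0$, then every $Z_j$ is zero and $\cE=\id$.
\item The map $\cE-\id$ is supported in a fixed compact subset of $\R^d$. Its derivatives of orders $0,\dots,r$ in all variables are $O(e^{-L})$.
\item The identity $\cE\circ\exp Z_p\circ\dots\circ\exp Z_1=\Theta^{La}$ holds in each of the cases
\[
\mu=\mu'=1;\qquad a=0\text{ and }\mu'=1;\qquad a=0\text{ and }\mu=0 .
\]
\end{enumerate}
\end{proposition}

Let $Z$ generate $\Theta$, and put $V=X+Z$. The horocycle flow has zero entropy, so $V$ has the required entropy.

We obtain $\Psi_L$ by composing four conjugacies. The first is the time-$(\pm\log L)$ map of the geodesic flow on $Y$, which sends $V$ to $L^{-1}X+Z$. The other three have the form $(y,x)\mapsto(y,G(y)x)$. If $Z'$ is tangent to the fibers $\T$, such a map sends $L^{-1}X+Z'$ to
\begin{equation}\label{eq:gauge}
L^{-1}X+L^{-1}(XG)\circ G^{-1}+G_*Z'.
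\end{equation}

\subsection{Concentrating the flow in a box}
After rescaling $X$ by a constant, choose a flow box $\cU=D\times(0,1)$ in $Y$. Here $D$ is an open disc, the coordinates are $(\zeta,t)$, and $X=\partial_t$.

The horocycle flow $n_t$ is minimal \cite{Hed}. So there are a finite smooth partition of unity $\{\phi_j\}$ and times $t_j$ with $n_{t_j}(\supp\phi_j)\subset\cU$. Put
\[
\upsilon=\sum_j\phi_j\circ n_{-t_j},\qquad \eta=\sum_j\int_{-t_j}^0\phi_j\circ n_t\,dt .
\]
Then $\upsilon$ is compactly supported in $\cU$ and $X\eta=1-\upsilon$. By \eqref{eq:gauge}, the conjugacy $G_1=\Theta^{-L\eta}$ gives the field $L^{-1}X+\upsilon Z$.

\subsection{Replacing the flow by shears}
Let $a(\zeta,t)=\int_0^t\upsilon(\zeta,t')\,dt'$ and $a(\zeta)=a(\zeta,1)$. Choose compactly supported smooth functions $\mu,\mu'\colon D\to[0,1]$. We require $\mu=1$ on the projection of $\supp\upsilon$, and $\mu'=1$ on $\supp\mu$. Apply Proposition~\ref{prop:shear} with the parameters $a(\zeta)$, $\mu(\zeta)$ and $\mu'(\zeta)$. At every $\zeta$, one of the three cases in (3) holds.

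Choose disjoint closed intervals $J_1<\dots<J_{p+1}$ in $(0,1)$. Let $b_j\colon(0,1)\to[0,1]$ be smooth, equal to $0$ to the left of $J_j$ and to $1$ to its right. For $L_0$ large, $\cE_b=\id+b(\cE-\id)$ is a diffeomorphism for all $b\in[0,1]$. Set
\[
w(\zeta,t)=\cE_{b_{p+1}(t)}\circ\exp(b_p(t)Z_p)\circ\dots\circ\exp(b_1(t)Z_1),
\qquad G_2=w\circ\Theta^{-La(\zeta,t)} .
\]
By (1) and (3), $G_2$ is the identity outside a compact subset of $\cU$. We extend it by the identity to $Y$. By \eqref{eq:gauge}, it gives the field
\begin{equation}\label{eq:letters}
L^{-1}X+L^{-1}\sum_{j=1}^p b_j'(t)Z_j+L^{-1}b_{p+1}'(t)\,(\cE-\id)\circ\cE_{b_{p+1}(t)}^{-1}.
\end{equation}
For each $j\le p+1$, the term containing $b_j'$ is supported over $S_j=\supp\mu'\times J_j$.

\subsection{Contracting the shears}
The compact sets $S_j$ are disjoint. Choose $f_1,\dots,f_d\in C^\infty(Y)$ with the following values on them: on $S_j$, the function $f_i$ equals $1$ if $j\le p$ and $i=i(j)$, and equals $0$ otherwise. Let $G_3$ multiply $x_i$ by $e^{-C_1Lf_i(y)}$, where $C_1$ is a constant.

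By \eqref{eq:gauge}, this conjugacy adds the field
\[
V_0=-C_1\sum_i(Xf_i)\,x_i\partial_i
\]
to \eqref{eq:letters}. It multiplies each term $b_j'Z_j$ by $e^{-C_1L}$, and it leaves the last term unchanged. The $Z_j$ have exponential bounds which do not involve $C_1$. So for $C_1$ large, all these terms have derivatives of orders $0,\dots,r$ which are $O(e^{-L})$. Their sum is $P_L$.

Finally, $\Psi_L$ is a composition of a fixed number of maps of three kinds: smooth flows run for time $O(L)$, shears with exponential bounds, and the maps $\cE_b$. Each of these and its inverse has exponential bounds. The same is therefore true of $\Psi_L^{\pm1}$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The action}
Take $B$, $E$ and $\tau$ from Theorem~\ref{thm:base}, and give $B$ the smooth structure of Theorem~\ref{thm:slow}. Multiply the function $L$ by a constant so that $L>L_0$. Let $q$ be the smooth extension of $1/L$ by zero. Put $M=B\times F$. This manifold depends only on $G$.

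Let $\phi^t$ and $\phi_0^t$ be the flows of $V$ and $V_0$. Define
\[
\alpha(\gamma)(b,x)=
\begin{cases}
\bigl(\gamma b,\ \Psi_{L(\gamma b)}\circ\phi^{\tau(\gamma,b)}\circ\Psi_{L(b)}^{-1}(x)\bigr),& b\in E,\\[2pt]
\bigl(\gamma b,\ \phi_0^{\tau(\gamma,b)}(x)\bigr),& b\notin E .
\end{cases}
\]
Since $\tau$ is a cocycle, this is an action by bijections. It is smooth on $E\times F$, which gives conclusion (3).

\begin{claim}
Each $\alpha(\gamma)$ is $C^r$.
\end{claim}

\begin{proof}
Put $V_q=V_0+qX+P_{1/q}$ for $0<q<1/L_0$, and $V_q=V_0+qX$ for $q\le0$. Replacing derivatives in $L$ by derivatives in $q=1/L$ costs only powers of $L$. So this family is jointly $C^r$, by Theorem~\ref{thm:flow} and Lemma~\ref{lem:ext}. Its flows $\phi_q^t$ are then jointly $C^r$ as well. We have
\[
\alpha(\gamma)(b,x)=\Bigl(\gamma b,\ \Xi\bigl(b,\phi_{q(b)}^{\tau(\gamma,b)}(x)\bigr)\Bigr),
\]
where $\Xi(b,\cdot)=\Psi_{L(\gamma b)}\circ\Psi_{L(b)}^{-1}$ for $b\in E$, and $\Xi(b,\cdot)=\id$ otherwise.

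It remains to show that $\Xi$ is $C^r$. Embed $F$ in a Euclidean space and write $\delta=L\circ\gamma-L$. On $E\times F$,
\[
\Xi(b,x)-x=\delta(b)\int_0^1(\partial_L\Psi)_{L(b)+t\delta(b)}\bigl(\Psi_{L(b)}^{-1}(x)\bigr)\,dt .
\]
The derivatives of the integral of orders $0,\dots,r$ are $O(e^{CL})$ for some $C$. Those of $\delta$ are $O(e^{-C'L})$ for every $C'$. Since $L$ is proper, Lemma~\ref{lem:ext} applies.
\end{proof}

\subsection{Fiber entropy}
The flow $\phi_0^t$ fixes the $Y$ coordinate and acts on each circle factor of $\T$ by homeomorphisms. By Theorem~\ref{thm:base}(1) and Lemma~\ref{lem:zero}, the restriction of $\alpha$ to the compact invariant set $(B\smallsetminus E)\times F$ has no fiber entropy. By Theorem~\ref{thm:base}(4), every $A$-invariant probability measure on $M^\alpha$ is carried by the suspension of this set. This gives conclusion (2).

\subsection{Topological entropy}
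If $\gamma$ has finite order, both sides of conclusion (1) are zero. Let $\gamma$ have infinite order, and let $m$ be an ergodic $\alpha(\gamma)$-invariant probability measure. If $m(E\times F)=0$, then $m$ has zero entropy by the preceding paragraph.

Suppose instead that $m(E\times F)=1$. On $E\times F$, the map $\alpha(\gamma)$ is conjugate to
\begin{equation}\label{eq:model}
(b,x)\mapsto\bigl(\gamma b,\phi^{\tau(\gamma,b)}(x)\bigr).
\end{equation}
If $\tau(\gamma,\cdot)=0$ almost everywhere, then the entropy of $m$ is that of its projection to $B$, which is zero. Otherwise, Poincar\'e recurrence, Theorem~\ref{thm:base}(2) and ergodicity show that $m$ projects to a point mass at a fixed point $b$. Its entropy is then at most $|\tau(\gamma,b)|\le\ell(\gamma)\psi(\gamma)$. The variational principle gives $\htop(\alpha(\gamma))\le\ell(\gamma)\psi(\gamma)$.

Conversely, let $v$ be tangent to an axis of $\gamma$, with $\psi(v)>0$. Let $b$ be the fixed point given by Theorem~\ref{thm:base}(3). By \eqref{eq:model}, the restriction of $\alpha(\gamma)$ to $\{b\}\times F$ has entropy $\ell(\gamma)\psi(v)$. Taking the supremum over $v$ completes the proof of (1). \qed

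\appendix
\section{Factorization into shears}\label{app}

We prove Proposition~\ref{prop:shear}. Until \S\ref{sec:cut}, a \emph{shear} is a map of a Euclidean space which adds to one coordinate a smooth function of the others.

For $m\times m$ matrices $A$ and $A'$, put
\[
\mathbf w(A,A')=
\begin{pmatrix}I&A\\0&I\end{pmatrix}
\begin{pmatrix}I&0\\-A'&I\end{pmatrix}
\begin{pmatrix}I&A\\0&I\end{pmatrix},
\qquad \Delta(A,A')=\mathbf w(A,A')\,\mathbf w(-I,-I).
\]
These are products of a fixed number of shears, even when $A$ and $A'$ depend on further coordinates. The map $\mathbf w(A,A^{-1})$ is $(u,v)\mapsto(Av,-A^{-1}u)$, and $\Delta(A,A^{-1})$ is $(u,v)\mapsto(Au,A^{-1}v)$.

\subsection{The flow}
The manifold $Y$ is parallelizable, so $Y\times\R^{m-3}$ embeds as an open subset of $\R^m$ for some $m$. Let $\cN$ be the image of the product of $Y$ with the open unit ball. Let $f^s$ be a compactly supported smooth flow on $\R^m$ whose restriction to $\cN$ is the geodesic flow times the identity.

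The unstable, stable and flow directions, together with the coordinates of the ball, give a frame $P(x)$ on $\cN$ with
\begin{equation}\label{eq:frame}
Df^s(x)=P(f^sx)\,\Lambda^sP(x)^{-1},\qquad \Lambda^s=\mathrm{diag}(e^s,e^{-s},1,\dots,1).
\end{equation}
Extend $P$ and $P^{-1}$ from $\cN$ to compactly supported smooth matrix functions $P$ and $P^*$ on $\R^m$.

Write points of $\R^{3m}$ as $z=(x,u,v)$. On $\Omega=\cN\times\R^{2m}$ consider the flow
\[
\hat f^s(x,u,v)=\bigl(f^sx,\ u,\ P(f^sx)^{-1}P(x)v\bigr).
\]
It fixes the ball coordinate of $x$, the vector $u$, and the vector $P(x)v$. So it is the geodesic flow times the identity. Choose an $\hat f$-invariant, compactly supported smooth function $\chi\colon\Omega\to[0,1]$ which takes the value $1$. Let $\cC\subset\Omega$ be a compact neighborhood of $\supp\chi$.

Let $b\colon\R\to[0,1]$ be smooth and supported in $[-1,1]$, with $b(0)=1$. Put $d=3m+1$ and write points of $\R^d$ as $(c,z)$. For $\mu\in[0,1]$ define
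\[
\Theta_\mu^t(c,z)=\bigl(c,\ \hat f^{\,t\,(b(c+\mu\chi(z))-b(c))}(z)\bigr)\qquad\text{for }z\in\Omega,
\]
and let $\Theta^t_\mu$ be the identity elsewhere. This is a compactly supported smooth flow. Set $\Theta=\Theta_1$.

Each nontrivial orbit of $\Theta$ lies in an invariant copy of $Y$, on which $\Theta$ is the geodesic flow at constant speed. These speeds have maximum modulus $1$, attained where $c=-1$ and $\chi=1$. The geodesic flow has entropy $1$, so the variational principle gives $\htop(\Theta^t)=|t|$.

\subsection{Approximating the flow on a compact set}
For $\eps>0$, apply the following three maps in succession:
\[
u\mapsto u+\eps^{-1}f^s(x),\qquad x\mapsto x-f^{-s}(\eps u),\qquad (x,u)\mapsto(\eps u,-\eps^{-1}x).
\]
Each is a product of a fixed number of shears. Their composition is
\[
Q_{s,\eps}(x,u)=\Bigl(f^sx+\eps u,\ \frac{f^{-s}(f^sx+\eps u)-x}{\eps}\Bigr).
\]
The second component equals $\int_0^1Df^{-s}(f^sx+t\eps u)u\,dt$. So $Q_{s,\eps}$ extends smoothly to all real $\eps$. One checks that its inverse is $Q_{-s,-\eps}$.

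Define a diffeomorphism $R_{s,\eps}$ of $\R^{3m}$ by applying $Q_{s,\eps}$ and then the following maps in order. In each step $x$ denotes the current first coordinate.
\begin{enumerate}
\item Apply $\Delta(P^*(f^{-s}x),P(f^{-s}x))$ to $(u,v)$.
\item Apply $\Lambda^s$ to $u$. This is $\Delta(e^s,e^{-s})$ in two coordinates.
\item Apply $\Delta(P(x),P^*(x))$ to $(u,v)$.
\item Apply $x\mapsto x-\eps u$.
\end{enumerate}
For $\eps>0$, the map $R_{s,\eps}$ is a product of a fixed number of shears. We have $Q_{s,0}(x,u)=(f^sx,Df^s(x)^{-1}u)$ and $Q_{0,\eps}(x,u)=(x+\eps u,u)$. Together with \eqref{eq:frame}, this gives
\begin{equation}\label{eq:R}
R_{s,0}=\hat f^s\ \text{ on }\Omega,\qquad R_{0,\eps}=\id\ \text{ on }\cC\text{ for small }\eps .
\end{equation}

Each derivative of $f^s$ in $(s,x)$ is $O(e^{C|s|})$. By the formulas above, $R_{s,\eps}^{\pm1}$ and each of their derivatives in $(s,\eps,z)$ are bounded by
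\begin{equation}\label{eq:moderate}
Ce^{C|s|}(1+|z|)^C,\qquad\text{uniformly for }0\le\eps\le1 .
\end{equation}

\subsection{Localizing by a commutator}
We have no control of $R_{s,\eps}$ far from $\cC$. A commutator removes the need for it. On $\R^d$ put
\[
S(c,z)=(c,R_{tb(c),\eps}(z)),\qquad T(c,z)=(c+\mu\chi(z),z),\qquad W_{t,\mu,\eps}=T^{-1}STS^{-1}.
\]
The map $R_{s,0}$ preserves $\chi$ and equals $\hat f^s$ on $\Omega$. Hence $W_{t,\mu,0}=\Theta_\mu^t$.

Now take $t=La$ with $|a|\le a_0$, and $\eps=e^{-C_0L}$. Here $C_0$ and then $L_0$ are chosen large. By \eqref{eq:R} and \eqref{eq:moderate},
\begin{equation}\label{eq:inside}
R_{s,\eps}(\supp\chi)\subset\cC\qquad\text{for }|s|\le a_0L .
\end{equation}

\begin{claim}
The map $W=W_{t,\mu,\eps}$ is the identity outside $[-3,3]\times\cC$.
\end{claim}

\begin{proof}
If $z\notin\cC$, then $T$ fixes $(c,z)$. By \eqref{eq:inside}, it also fixes $S^{-1}(c,z)$. So $W$ fixes $(c,z)$.

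If $|c|>3$, then $b$ vanishes on $[c,c+1]$. So $W$ fixes $z$ and adds $\mu(\chi(R_{0,\eps}^{-1}z)-\chi(z))$ to $c$. This is zero, because the bijection $R_{0,\eps}$ is the identity on $\cC$.
\end{proof}

Put $\cE=\Theta_\mu^t\circ W^{-1}$. It is supported in $[-3,3]\times\cC$, and it is the identity if $\mu=0$. Regard $\eps$ for a moment as an independent variable. Then $\cE=\id$ at $\eps=0$. By \eqref{eq:moderate}, its derivatives of order at most $r+1$ in $(t,\mu,\eps,c,z)$ are $O(e^{C|t|})$ on $[-3,3]\times\cC$.

Therefore the derivatives of $\cE-\id$ of orders $0,\dots,r$ in $(L,a,\mu,c,z)$ are $O(e^{-C_0L}e^{C'L})$, where $C'$ does not depend on $C_0$. Taking $C_0\ge C'+1$ gives conclusion (2). The same estimates show that $\cE$ has exponential bounds.

\subsection{Extending the shears to $\T$}\label{sec:cut}
With $C_0$ fixed, each shear in $R_{s,\eps}$ grows at most linearly, with constant $e^{CL}$. So there is $C_2$ such that all successive images of $\cC$ under the shears of $R_{s,\eps}$, or of its inverse, lie in the cube $[-e^{C_2L},e^{C_2L}]^{3m}$.

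Fix a compactly supported smooth function $\varsigma$ equal to $1$ on $[-1,1]$. In each shear $z_i\mapsto z_i+g$ of $R_{s,\eps}$, multiply $g$ by $\prod_{j\ne i}\varsigma(e^{-C_2L}z_j)$. Call the resulting product $\tilde R_{s,\eps}$. Then $\tilde R_{s,\eps}^{\pm1}=R_{s,\eps}^{\pm1}$ on $\cC$.

Replacing $R$ by $\tilde R$ does not change $STS^{-1}$. Indeed, by \eqref{eq:inside}, both versions fix $(c,z)$ if $z\notin\cC$. If $z\in\cC$, then both versions of $S^{-1}$ give the same point $(c,z_1)$. If $\chi(z_1)=0$, both versions again fix $(c,z)$. Otherwise $z_1\in\cC$, where $R$ and $\tilde R$ agree.

Substitute $s=Lab(c)$, which vanishes for $|c|\ge1$. The modified shears of $S^{\pm1}$, and the shears $T^{\pm1}$, are now time-one maps of shear fields on $\T$. These fields have exponential bounds. In affine coordinates this follows from the formulas. In a chart at infinity, each differentiation costs a further factor $O(e^{2C_2L})$ on the support.

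Finally, multiply the fields which make up $S^{\pm1}$ by $\mu'$. Let $Z_1,\dots,Z_p$ be the resulting fields in $T^{-1}STS^{-1}$, in order of application. They vanish if $\mu=\mu'=0$, which gives (1).

If $\mu'=1$, their product is $W$, and $\cE\circ W=\Theta_\mu^{La}$. This equals $\Theta^{La}$ if $\mu=1$ or $a=0$. If $\mu=0$, then their product and $\cE$ are both the identity, for every $\mu'$. This gives (3) and proves Proposition~\ref{prop:shear}. \qed

\end{document}
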